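# Spectral Estimators for Generalized Linear Models with Deterministic Designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weak recovery of a Gaussian parameter vector in a high-dimensional generalized linear model with an even link, such as phase retrieval. Sharp thresholds for spectral estimators are known for Gaussian and for orthogonally invariant random designs. We determine the threshold for a *fixed* design matrix, assuming only that it has bounded norm and incoherent rows. The threshold is governed by one number $\theta$: the top eigenvalue of the entrywise square of the off-diagonal Gram matrix, weighted by the Fisher information of the links. If $\theta>1$, a spectral estimator achieves weak recovery, and we compute its overlap exactly under a spectral gap condition. If $\theta<1$, no choice of preprocessing produces an informative outlier, and a lower bound holds against all functions of degree up to a small power of the sample size. The known thresholds are special cases. In general, however, $\theta$ is not a function of the singular values of the design, and the formula for invariant designs turns out to be the worst case for given singular values.

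## 1 Introduction

In a generalized linear model (GLM), one estimates $\beta^*\in\mathbb R^d$ from covariates $x_1,\dots,x_n\in\mathbb R^d$ and labels
$$y_i=q_i(\langle x_i,\beta^*\rangle,\varepsilon_i),\qquad 1\le i\le n, \tag{1.1}$$
where the links $q_i$ are known and the $\varepsilon_i$ are independent noise variables. Suppose the labels do not depend on the sign of $\langle x_i,\beta^*\rangle$, as in phase retrieval. Then the main obstacle is *weak recovery*: finding $\hat\beta$ whose overlap $|\langle\hat\beta,\beta^*\rangle|/(\|\hat\beta\|\|\beta^*\|)$ does not vanish. The standard tool is the principal eigenvector of
$$D=\sum_{i=1}^n\mathcal T_i(y_i)\,x_ix_i^\top, \tag{1.2}$$
for suitable preprocessing functions $\mathcal T_i$.

When $n$ is proportional to $d$, this estimator has a phase transition. The transition was located and optimized for i.i.d. Gaussian designs in [LL20, MM19, LAL19], and for Haar designs in [DBMM20]. Zhang, Ji, Venkataramanan and Mondelli then treated correlated Gaussian designs [ZJVM23] and bi-orthogonally invariant designs [ZJVM26]. The latter work attains the threshold predicted in [MLKZ20].

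All these results need the design $X=[x_1,\dots,x_n]^\top$ to be random, with a law invariant under rotations of the samples. Their motivation, however, is structured data from genomics and imaging, which has no such symmetry. The real-data experiments in [ZJVM23] fix one matrix and draw only $\beta^*$ at random, and [ZJVM26] leaves open the class of designs for which its theory is valid. This paper addresses the underlying question: given one matrix $X$, what decides whether spectral methods succeed?

### 1.1 Main results

Scale the rows of $X$ to unit length, absorbing their norms into the links. Let $S$ be the $n\times n$ matrix with zero diagonal and $S_{ij}=\langle x_i,x_j\rangle^2$ for $i\ne j$. With $g_i=\langle x_i,\beta^*\rangle$, define
$$t_i=\mathbb E[g_i^2-1\mid y_i],\qquad J_i=\mathbb E\,t_i^2,\qquad \theta=\lambda_1\Big(\big(\sqrt{J_i}\,S_{ij}\sqrt{J_j}\big)_{i,j\le n}\Big). \tag{1.3}$$

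**Theorem** (informal version of Theorems 3.1, 3.2 and 3.3). *Let $X$ be any deterministic matrix with bounded norm and incoherent rows, let $\beta^*$ be standard Gaussian, and let the links be even.*

1. *If $\theta>1$, the matrix $(XX^\top-I)\,\mathrm{diag}(t)$ has an outlier eigenvalue near $\theta$, and its outlying eigenvectors achieve weak recovery. When the top eigenvalue in (1.3) is isolated, the resulting estimator is the principal eigenvector of a matrix of the form (1.2), and its overlap has an explicit formula.*
2. *If $\theta<1$, no bounded preprocessing gives an informative outlier of (1.2). Moreover, no test of degree $n^{c}$ strongly separates the labels from labels that are independent across samples.*

The design need not have any invariance or a limiting spectrum, and the samples may be heterogeneous. The preprocessing $t_i$ involves the design only through the norm of the $i$-th row. Thus the universality of the optimal preprocessing, found in [ZJVM23] for Gaussian covariates, holds for every incoherent design.

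The threshold itself is not universal. For a common link, the formula of [MLKZ20, ZJVM26] uses the *average* row sum of $S$, whereas the true threshold uses its *top eigenvalue*. The two agree when the row sums are constant. Otherwise recovery starts strictly earlier (Section 4).

### 1.2 Technical ideas

Since $X$ is fixed, we cannot condition on one direction of the design and treat the rest as fresh noise. Instead we use the randomness of $\beta^*$. The off-diagonal Gram matrix $A=XX^\top-I$ is correlated with $gg^\top$, and we subtract this correlation:
$$A_{ij}=W_{ij}+S_{ij}\,g_ig_j .$$
The second term is approximately of bounded rank and creates the outliers. We show that $W$ acts as noise, by computing moments of products of up to $\log^2 n$ factors. Three facts drive the computation.

- The subtraction cancels the diagrams that carry the signal, through a sign-reversing involution.
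- Each simple edge in an induced union of paths gains a factor $n^{-1/2}$, because $\|A\|$ is bounded. This replaces averaging over the design.
- The remaining diagrams consist mostly of chains of double edges, which are governed by $S$.

The same estimates give the lower bound.

### 1.3 Related work

**Spectral methods.** For Gaussian designs, the non-symmetric matrix we analyze is the linearization of approximate message passing (AMP); see [MM19, MKLZ22, DDM25]. Its symmetric form uses the preprocessing class of [ZJVM26]. Multi-index models with Gaussian designs are treated in [KMP26]. The paper [ZJVM23] covers general i.i.d. priors and gives overlaps for a wider class of preprocessing functions and links. We do not recover those parts of it.

**Universality for structured matrices.** Dudeja and Bakhshizadeh [DB22] compared subsampled Hadamard and Haar designs for a fixed number of linearized AMP iterations, and used Mehler's formula to handle the dependence between labels. Other results on a fixed number of iterations, with nearly or fully deterministic matrices, include [DLS23, WZF24, GJKP26]. Our diagrams are in this tradition. A fixed number of iterations does not locate extreme eigenvalues, so we need estimates with the correct exponential rate in the number of steps.

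**Random matrix theory.** Outliers that follow a signal matrix outside a disc determined by a variance matrix are familiar from non-backtracking operators [BLM18, SM22]. Thresholds given by the top eigenvalue of a variance profile appear for inhomogeneous spiked Wigner models [GKKZ22]. In these works the matrix entries are independent, while here they are deterministic.

**Low-degree lower bounds.** We use the framework of [Hop18, KWB19], with coordinate degree as in [Kun24]. For single-index models with i.i.d. Gaussian designs, see [DPLB24].

## 2 Preliminaries

For a vector $x$, we write $[x]$ for the diagonal matrix with diagonal $x$. Products and powers of vectors are entrywise. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm. We consider sequences of models with $n\to\infty$, and "w.h.p." means with probability tending to one.

### 2.1 Generalized linear models with deterministic designs

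Set $g=X\beta^*$, $A=XX^\top-I$ and $S_{ij}=A_{ij}^2$. Fix $K\ge2$, and let $c_0>0$ be a sufficiently small absolute constant. We assume the following.

- **(A1)** $\beta^*\sim\mathsf N(0,I_d)$ and $d\le Kn$.
- **(A2)** $X$ is deterministic, $\|x_i\|=1$ for all $i$, and $\|XX^\top\|\le K$.
- **(A3)** $\max_{i,j}|A_{ij}|\le n^{-1/2+c_0}$ and $\max_i\sum_jA_{ij}^4\le K/n$.
- **(A4)** Given $\beta^*$, the labels are independent, $y_i\sim P_i(\cdot\mid g_i)$, and $P_i(\cdot\mid g)=P_i(\cdot\mid -g)$.

Under (A2), $n\le Kd$ and $\|A\|\le K$, so a typical entry of $A$ is at most of order $n^{-1/2}$. Assumption (A3) says that no entries are much larger. It implies
$$\|S\|\le\|S\|_F\le\sqrt K,\qquad \|Se_i\|\le\sqrt{K/n},\qquad \textstyle\sum_jS_{ij}\le\sqrt K. \tag{2.1}$$
Assumption (A4) selects the case in which weak recovery is difficult. If instead $\mathbb E[g_i\mid y_i]$ has non-vanishing variance, then the linear estimator $\sum_i\mathbb E[g_i\mid y_i]\,x_i$ is already correlated with $\beta^*$.

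### 2.2 Spectral estimator

Let $\tau_i=\tau_i(y_i)$ be preprocessed labels, and put
$$a_i=\mathbb E[\tau_ig_i^2],\qquad v_i=\mathbb E[\tau_i^2],\qquad b_i=\mathbb E[\tau_i^2g_i^2].$$

- **(A5)** $\mathbb E\tau_i=0$, $a_i\ge0$, and $\|\tau_i\|_{L^p}\le Kp$ for all $p\ge1$.

By Jensen's inequality, $\tau=t$ from (1.3) always satisfies (A5), and it has $a=v=J$. Define
$$T=[\tau],\qquad B=AT=(XX^\top-I)\,T .$$
If the eigenvalue $\hat\mu$ of $B$ with largest real part is real and simple, with eigenvector $\hat u$, our estimator is
$$\hat\beta=X^\top T\hat u. \tag{2.2}$$

## 3 Main results

Define
$$M=[a]^{1/2}S[a]^{1/2},\qquad \mu=\lambda_1(M),\qquad \rho=\big\|[v]^{1/2}S[v]^{1/2}\big\| .$$
Suppose $\mu>\sqrt\rho$. Choose a top eigenvector $\phi\ge0$ of $M$ with $\|\phi\|^2=n$, and set $w=\mu^{-1}S[a]^{1/2}\phi$. Then
$$w\ge0,\qquad S[a]w=\mu w,\qquad \langle a,w^2\rangle=n. \tag{3.1}$$
For $h\in\mathbb R^n$, define the vector
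$$\sigma(h)=S(bh^2)+\mathrm{diag}\big(A[ah]A[ah]A\big)-\big(S(ah)\big)^2 .$$
The overlap will be given by the number $\eta>0$ with
$$\eta^2=\frac{\langle a,w\rangle^2}{d\,\big(\langle b+\mu a,w^2\rangle+\langle v,(\mu^2I-S[v])^{-1}\sigma(w)\rangle\big)}. \tag{3.2}$$
Throughout, $\kappa>0$ is a fixed margin, and the constants $C,c>0$ may depend on $K$ and $\kappa$.

**Theorem 3.1** (Performance of the spectral estimator). *Assume (A1)–(A5), and let $\Omega=\{z\in\mathbb C:|z|\ge\sqrt\rho+\kappa\}$.*

1. *Fix $\epsilon>0$. W.h.p., every eigenvalue of $B$ in $\Omega$ is within $\epsilon$ of an eigenvalue of $M$. Moreover, w.h.p., $B$ and $M$ have equally many eigenvalues in every closed disc in $\Omega$ whose boundary has distance at least $\epsilon$ from the spectrum of $M$.*
2. *Suppose $\mu\ge\sqrt\rho+3\kappa$. Consider the real invariant subspace of $B$ for the eigenvalues with real part above $\mu-\kappa$, and let $\mathcal V$ be its image under $X^\top T$. Then $\eta\ge c$, w.h.p. $\dim\mathcal V\le C$, and the orthogonal projection $\Pi_{\mathcal V}$ satisfies*
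$$\|\Pi_{\mathcal V}\beta^*\|/\|\beta^*\|\ge\eta-o_{\mathbb P}(1).$$
3. *Suppose also that $\lambda_2(M)\le\mu-2\kappa$. Then w.h.p. $\hat\mu$ is real and simple, and*
$$\hat\mu=\mu+o_{\mathbb P}(1),\qquad \frac{|\langle\hat\beta,\beta^*\rangle|}{\|\hat\beta\|\,\|\beta^*\|}=\eta+o_{\mathbb P}(1).$$

**Remark** (Why a subspace appears). If $X$ is block diagonal, the relative signs of the blocks of $\beta^*$ are not identifiable, and the top eigenvalue of $M$ can be multiple. Item 2 covers such designs. A uniformly random unit vector in $\mathcal V$ has overlap bounded away from zero in probability.

### 3.1 Optimal spectral methods for deterministic designs

**Theorem 3.2** (Optimal spectral threshold). *Assume (A1)–(A4), and let $\theta$ be given by (1.3).*

1. *Suppose $\theta\ge1+\kappa$ and take $\tau=t$. Then $\mu=\rho=\theta$, and item 2 of Theorem 3.1 applies with a smaller margin. Hence weak recovery is achieved in polynomial time. If also $\lambda_2(M)\le\theta-\kappa$, then item 3 applies, and w.h.p. $\hat\beta$ is the principal eigenvector of (1.2) with*
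$$\mathcal T_i(y_i)=\frac{t_i}{\hat\mu+t_i}. \tag{3.3}$$
2. *Suppose $\theta\le1-\kappa$, and let the $\mathcal T_i$ be any uniformly bounded functions. Suppose the empirical spectral distribution of $D$ converges in probability to a deterministic law $\nu$ with right edge $\lambda_+$. Then, for each $\epsilon>0$, the projection of $\beta^*/\|\beta^*\|$ on the eigenvectors of $D$ with eigenvalues above $\lambda_++\epsilon$ tends to zero in probability. If $\nu(\{\lambda_+\})=0$, the overlap of the principal eigenvector also tends to zero in probability.*

Item 2 is unchanged if $D$ is perturbed by $o_{\mathbb P}(1)$ in operator norm. It therefore also covers preprocessing with a data-dependent parameter that concentrates.

### 3.2 A lower bound beyond spectral methods

Let $\mathbb P$ be the law of the model. Let $\mathbb Q$ be the law under which the pairs $(g_i,y_i)$ keep their marginals but are independent. A function of $y$ has *degree at most $k$* if it is a sum of functions in $L^2(\mathbb Q)$, each depending on at most $k$ labels. These functions may depend on $X$ arbitrarily.

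**Theorem 3.3** (Low-degree lower bound). *Assume (A1)–(A4) and $\theta\le1-\kappa$. For all large $n$, every scalar function $f$ and every $d\times d$ matrix-valued function $F$ of degree at most $n^{c_0}$ satisfy*
$$|\mathbb E_{\mathbb P}f|\le C\,(\mathbb E_{\mathbb Q}f^2)^{1/2},\qquad \big|\mathbb E_{\mathbb P}\langle F,\beta^*\beta^{*\top}\rangle\big|\le C\sqrt d\;\big(\mathbb E_{\mathbb Q}\|F\|_F^2\big)^{1/2}.$$

The first inequality is the usual low-degree criterion for hardness of detection. The second says that, with this normalization, no low-degree estimate of $\beta^*\beta^{*\top}$ beats the identity matrix by more than a constant factor. Non-vanishing correlation would require order $d$ in place of $\sqrt d$.

## 4 Examples

In the random examples we rescale the rows to unit length and condition on the design. Let $\delta=n/d$, and let all samples share one link unless stated otherwise.

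**Constant row sums.** If $S\mathbf 1=s\mathbf 1$, then $\theta=Js$. With $s_3=\frac1n\operatorname{tr}A^3$, formula (3.2) becomes
$$\eta^2=\delta a^2\Big(b+sa^2+v\,\frac{sb+a^2(s_3-s^2)}{s^2a^2-sv}\Big)^{-1}. \tag{4.1}$$

**Correlated Gaussian designs.** Let the rows be i.i.d. $\mathsf N(0,\Sigma)$, with $\|\Sigma\|$ bounded and $\frac1d\operatorname{tr}\Sigma^k\to m_k>0$. Given one row, its inner products with the other rows are i.i.d. Gaussian. This gives (A3) w.h.p., and all row sums of $S$ approach $s=\delta m_2/m_1^2$. The condition $Js>1$ is the threshold of [ZJVM23], and of [MM19] when $\Sigma=I$. Inserting $s_3=\delta^2m_3/m_1^3$ in (4.1) reproduces the overlap formula of [ZJVM23] for the preprocessing $\tau/(\mu+\tau)$.

**Orthogonally invariant designs.** Here the off-diagonal part of each row of $XX^\top$ is spherically symmetric, which again gives (A3). The row sums approach $\frac1n\operatorname{tr}(XX^\top)^2-1$, and we obtain the threshold of [MLKZ20, ZJVM26].

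**Tight frames.** If $X^\top X=\delta I$, then $s=\delta-1$ and $s_3=(\delta-1)(\delta-2)$. For noiseless phase retrieval, $t_i=g_i^2-1$, $a=v=J=2$ and $b=10$. The threshold is then $\delta=3/2$, and above it $\eta^2=\delta(2\delta-3)/(2\delta^2-3)$. For instance, if $X$ stacks the identity and an orthogonal Hadamard matrix, then $\eta^2=2/5$.

**Heterogeneous samples.** Suppose there are boundedly many populations. Population $k$ has $\delta_kd$ samples, covariance $\Sigma_k$ with bounded norm and trace $d$, and information $J_k$. Then
$$\theta=\lambda_1\Big(\big(\sqrt{\delta_kJ_k\,\delta_lJ_l}\;\tfrac1d\operatorname{tr}\Sigma_k\Sigma_l\big)_{k,l}\Big)+o_{\mathbb P}(1).$$

**Singular values do not determine the threshold.** For a common link,
$$\theta=J\lambda_1(S)\ \ge\ \tfrac Jn\,\mathbf 1^\top S\mathbf 1=J\Big(\tfrac1n\operatorname{tr}(XX^\top)^2-1\Big).$$
When $J>0$, equality holds exactly when the row sums of $S$ are constant. So the formula for invariant designs is always a sufficient condition for weak recovery, but it need not be necessary. For example, take two isotropic populations on complementary halves of the coordinates, containing $3/4$ and $1/4$ of the samples. Then $\theta\approx\frac32J\delta$, while the right-hand side is approximately $\frac54J\delta$.

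## 5 Proof of Theorem 3.1

### 5.1 Overview of the argument

Let $G=[g]$ and $W=A-GSG$, so that
$$B=WT+GSGT .$$
Section 5.2 states a moment estimate for powers of $WT$, whose proof is in Appendix A. Section 5.3 deduces that $WT$ has no eigenvalue in $\Omega$ and that $GSGT$ creates the eigenvalues of $M$. Section 5.4 computes the eigenvector.

We write
$$L=n^{c_0},\qquad k_n=\lceil\log^2n\rceil,\qquad \bar\rho=(\sqrt\rho+\kappa/2)^2,\qquad Y_j(h)=(WT)^jGh .$$
Since $\rho\le C$, there is a constant $q<1$ with $\sqrt{\bar\rho}\le q|z|$ on $\Omega$.

### 5.2 Powers of the centered matrix

**Proposition 5.1.** *Let $\Lambda$ be diagonal, with entries $\Lambda_i(g_i,y_i)$ that are even in $g_i$ and satisfy $\|\Lambda_i\|_{L^p}\le Cp^4$. Put $\lambda_i=\mathbb E\Lambda_i$. Let $0\le j'\le j\le k_n$ and $h,h'\in[-1,1]^n$, with $h'=h$ if $j=j'\ge1$. Then $Z=\langle Y_j(h),\Lambda Y_{j'}(h')\rangle$ satisfies*
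$$\mathbb EZ=O\big(n^{3/4}\bar\rho^{(j+j')/2}\big)+\begin{cases}\sum_ih_ih_i'\,\mathbb E[\Lambda_ig_i^2],&j=j'=0,\\ \langle\lambda,(S[v])^{j-1}\sigma(h)\rangle,&j=j'\ge1,\\ 0,&j\ne j',\end{cases}$$
*uniformly in $j,j',h,h'$. For fixed $j$, we also have $\operatorname{Var}Z=O(n)$, uniformly in $h,h'$.*

Let $N=I+G^2+T^2$, which dominates $I$, $|T|$ and $|GT|$. By $\|A\|\le K$, (2.1) and Cauchy–Schwarz, $|\sigma(h)|\le CS(h^2)$ entrywise. By (2.1), every entry of $S([v]S)^{j-1}\mathbf 1$ is at most $C\bar\rho^j$. Proposition 5.1 with $\Lambda=N^2$ therefore gives, for all $h\in\mathbb R^n$ and $j\le k_n$,
$$\mathbb E\|NY_j(h)\|^2\le C\bar\rho^j\big(\|h\|^2+n^{3/4}\|h\|_\infty^2\big). \tag{5.1}$$
Summing over the columns $h$ of $S$, whose entries are at most $L^2/n$, yields
$$\mathbb E\|N(WT)^jGS\|_F^2\le C\bar\rho^j. \tag{5.2}$$

### 5.3 Eigenvalues outside the bulk

Define
$$\mathcal U(z)=\sum_{j\ge0}z^{-j}(WT)^jGS,\qquad \mathcal K(z)=z^{-1}GT\,\mathcal U(z),\qquad \mathcal E(z)=\mathcal K(z)-z^{-1}[a]S .$$

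**Lemma 5.2.** *W.h.p. the spectral radius of $WT$ is less than $\sqrt\rho+\kappa$. Uniformly over $z\in\Omega$,*
$$\|N\mathcal U\|=O_{\mathbb P}(1),\qquad \|S\mathcal E\|=o_{\mathbb P}(1),\qquad \|N\mathcal U\mathcal E\|=o_{\mathbb P}(1).$$

*Proof.* Summing (5.1) over the standard basis vectors gives $\mathbb E\|(WT)^jG\|_F^2\le Cn^{7/4}\bar\rho^j$. Also $\min_i|g_i|\ge n^{-2}$ w.h.p. By Markov's inequality and a union bound, w.h.p. $\|(WT)^j\|\le n^3\bar\rho^{j/2}$ for all $j\le k_n$. Submultiplicativity then gives
$$\|(WT)^j\|\le n^{6j/k_n}\bar\rho^{j/2}\qquad\text{for all }j\ge k_n .$$
As $n^{6/k_n}\to1$, this bounds the spectral radius.

W.h.p. the norms of $G,T,N,W$ are at most powers of $\log n$. Hence the terms $j>k_n$ of $N\mathcal U$ sum to $o_{\mathbb P}(1)$. By (5.2), for every fixed $j_0$,
$$\sup_{z\in\Omega}\sum_{j\ge j_0}|z|^{-j}\|N(WT)^jGS\|\le\zeta_{j_0}+o_{\mathbb P}(1),\qquad \mathbb E\zeta_{j_0}\le Cq^{j_0}. \tag{5.3}$$
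This proves the first bound, and shows that $\mathcal K$ and $\mathcal E$ are $O_{\mathbb P}(1)$.

Write $\mathcal E=\sum_jz^{-j-1}\mathcal E_j$, where $\mathcal E_0=(G^2T-[a])S$ and $\mathcal E_j=GT(WT)^jGS$ for $j\ge1$. The $(k,l)$ entry of $S\mathcal E_j$ is $\langle Y_j(Se_l),TY_0(Se_k)\rangle$, minus its mean when $j=0$. For fixed $j$, Proposition 5.1 gives
$$\mathbb E\|S\mathcal E_j\|_F^2\le n^2\,(L^2/n)^4\,O(n^{3/2})=O(L^8n^{-1/2}).$$
For fixed $j'$, the norm of $N(WT)^{j'}G$ is w.h.p. at most a power of $\log n$. Hence $N(WT)^{j'}GS\mathcal E_j\to0$ in probability. Thus $S\mathcal E$ and $N\mathcal U\mathcal E$ tend to zero when both series are truncated at $j_0$. Letting $j_0\to\infty$ in (5.3) completes the proof. ∎

*Proof of item 1.* Since $\mathcal U(z)=z(z-WT)^{-1}GS$, we have on $\Omega$
$$\det(z-B)=\det(z-WT)\det(I-\mathcal K),\qquad (z-B)\,\mathcal U=z\,GS\,(I-\mathcal K). \tag{5.4}$$
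By Lemma 5.2, both $\mathcal K\mathcal E$ and $\mathcal E^2=\mathcal K\mathcal E-z^{-1}[a]S\mathcal E$ are $o_{\mathbb P}(1)$ uniformly on $\Omega$. In particular, w.h.p. $I+\mathcal E$ is invertible throughout $\Omega$. Next,
$$(I-\mathcal K)(I+\mathcal E)=I-z^{-1}[a]S-\mathcal K\mathcal E, \tag{5.5}$$
$$(I-z^{-1}[a]S)^{-1}=I+[a]^{1/2}(z-M)^{-1}[a]^{1/2}S .$$
The last matrix is bounded at points of $\Omega$ with distance at least $\epsilon$ from the spectrum of $M$. So w.h.p. $I-z^{-1}[a]S-s\mathcal K\mathcal E$ is invertible at all such points, for all $s\in[0,1]$.

By (5.4) and (5.5), $B$ has no eigenvalue at these points. By homotopy in $s$ and the argument principle, $\det(z-B)$ and $\det(I-z^{-1}[a]S)=\det(I-z^{-1}M)$ have equally many zeros in each of the stated discs. ∎

### 5.4 Concluding the proof of Theorem 3.1

Assume $\mu\ge\sqrt\rho+3\kappa$. As $\|M\|_F\le C$, at most $C$ eigenvalues of $M$ exceed $\kappa$. We can therefore choose two circles centered at $\mu$, with radii in $(\kappa/2,\kappa)$ and $(5\kappa/4,7\kappa/4)$, at distance at least $c$ from the spectrum of $M$.

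Item 1, applied to the larger circle, gives $\dim\mathcal V\le C$. If $\lambda_2(M)\le\mu-2\kappa$, it shows that exactly one eigenvalue of $B$, counted with multiplicity, has real part above $\mu-\kappa$. That eigenvalue is then real and simple, and it equals $\mu+o_{\mathbb P}(1)$.

Let $\Pi$ be the Riesz projector of $B$ for the smaller circle. Put $h=aw/\mu$, so that $Sh=w$, $[a]Sh=\mu h$ and $\|h\|=O(\sqrt n)$. For $z$ on this circle, (5.4) and (5.5) give
$$(z-B)^{-1}Gw=z^{-1}\,\mathcal U\,(I+\mathcal E)\big(I-z^{-1}[a]S-\mathcal K\mathcal E\big)^{-1}h=\frac{\mathcal U(z)h}{z-\mu}+\mathrm{err}(z).$$
By Lemma 5.2, $\sup_z\|N\,\mathrm{err}(z)\|=o_{\mathbb P}(\sqrt n)$. Set
$$\tilde Y=\Pi Gw,\qquad Y=\mathcal U(\mu)h=\sum_{j\ge0}\mu^{-j}Y_j(w).$$
Integrating around the circle, first against $1$ and then against $z$, we get
$$\|N(\tilde Y-Y)\|=o_{\mathbb P}(\sqrt n),\qquad \|B\tilde Y-\mu Y\|=o_{\mathbb P}(\sqrt n).$$
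The vector $\tilde\beta=X^\top T\tilde Y$ lies in $\mathcal V$, and under the hypothesis of item 3 it is a multiple of $\hat\beta$. Since $XX^\top T=T+B$,
$$\langle\tilde\beta,\beta^*\rangle=\langle Y,TY_0(\mathbf 1)\rangle+o_{\mathbb P}(n),\qquad \|\tilde\beta\|^2=\langle Y,(T^2+\mu T)Y\rangle+o_{\mathbb P}(n).$$

By (2.1) and $w=Sh$, we have $\|w\|_\infty\le C$. Truncate the series for $Y$ using (5.3), and apply Proposition 5.1 to each remaining term. For $\Lambda=T^2+\mu T$ we have $\lambda=v$, so
$$\langle\tilde\beta,\beta^*\rangle=\langle a,w\rangle+o_{\mathbb P}(n),$$
$$\|\tilde\beta\|^2=\langle b+\mu a,w^2\rangle+\sum_{j\ge1}\mu^{-2j}\langle v,(S[v])^{j-1}\sigma(w)\rangle+o_{\mathbb P}(n).$$
The main term on the last line is the parenthesis in (3.2), and it is at most $Cn$. By (3.1), $\langle a,w\rangle\ge n/\|w\|_\infty\ge cn$. Cauchy–Schwarz then shows that $\|\tilde\beta\|^2\ge cn$ w.h.p.

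As $\|\beta^*\|^2/d\to1$, the overlap of $\tilde\beta$ is $\eta+o_{\mathbb P}(1)$, and $\eta\ge c$. This proves items 2 and 3. ∎

## 6 Discussion

**Computational and statistical limits.** Theorem 3.3 is evidence that $\theta=1$ is the threshold for all efficient algorithms, but it does not prove this. Its estimation bound is normalized under $\mathbb Q$, and we have not proved the version normalized under $\mathbb P$. The threshold is not information-theoretic in general: for noiseless phase retrieval with Haar columns it lies at $\delta=3/2$, whereas recovery is statistically possible from $\delta=1$ [MLKZ20].

**Other models.** We treat real designs and a Gaussian parameter. Complex designs call for directed diagrams. Non-Gaussian priors should require a delocalization condition on the columns of $X$. If $A$ has entries much larger than (A3) allows, its local geometry can matter, and we make no claim in that case.

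**Choice of design.** Formula (1.3) can be evaluated on a given data matrix before any labels are collected. It thus gives a concrete objective for choosing covariates or measurement masks.

## Appendix A. Details of the proof of Theorem 3.1

Below, $C_0$ denotes absolute constants that do not depend on $c_0$. We take $n$ large, so that every constant and every fixed power of $\log n$ is at most $L$.

### A.1 Diagrams

A *diagram* is a loopless multigraph $H=(V,E)$ with $|V|\le L$, together with weights $f_u\in\mathbb R^n$ for $u\in V$. Its value is
$$\operatorname{val}(H)=\sum_{\iota}\ \prod_{uu'\in E}A_{\iota(u)\iota(u')}\prod_{u\in V}f_u(\iota(u)),$$
where $\iota$ ranges over injective maps $V\to\{1,\dots,n\}$ and edges are counted with multiplicity. We use the following terms.

- An edge is *simple* if it has multiplicity one.
- A vertex is *regular* if it has exactly two neighbors and is joined to each by a double edge.
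- A *ring* is a component that is a cycle of double edges. A quadruple edge counts as a ring of length two.

Set
$$e(H)=|V|-\tfrac12|E|=\sum_u\Big(1-\frac{\deg u}4\Big),\qquad \xi(H)=\frac12\sum_u(\deg u-4)_+ .$$
Let $r(H)$ be the largest number of simple edges in an induced subgraph that, ignoring multiplicities, is a disjoint union of paths.

**Lemma A.1.** *Let $\omega\in[0,L]^n$ and $\bar\rho\in[1/L,L]$ satisfy $\|[\omega]^{1/2}S[\omega]^{1/2}\|\le\bar\rho$. Let $V_0$ be a set of regular vertices that contains no whole component. Suppose $|f_u|\le\omega$ for $u\in V_0$ and $|f_u|\le1$ otherwise. Put $\Delta=\sum_{u\notin V_0}\deg u$. Then*
$$|\operatorname{val}(H)|\le\bar\rho^{|V_0|}L^{C_0\Delta}\,n^{e(H)-r(H)/2}.$$
*Adding a ring of length $k$ with weights bounded by $\omega$ multiplies this bound by $\operatorname{tr}([\omega]S)^k$. With $r(H)$ replaced by $0$, the bound also holds for the sum of absolute values over all maps $\iota$.*

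*Proof.* Let $U$ induce a union of paths with $r=r(H)$ simple edges. We may assume that every vertex of $U$ is an endpoint of one of these edges. Then $U\cap V_0=\emptyset$ and $|U|\le\Delta$.

Fix $\iota$ outside $U$. To remove the injectivity constraint within $U$, use a uniformly random coloring $\chi:\{1,\dots,n\}\to U$, as in color coding [AYZ95]:
$$\mathbb 1\{\iota|_U\text{ is injective}\}=|U|^{|U|}\,\Pr\big(\chi(\iota(u))=u\text{ for all }u\in U\big).$$
For fixed $\chi$, absorb three things into the weights on $U$: the color constraints, the constraints of avoiding the fixed labels, and the edges leaving $U$. The sum over $\iota|_U$ then factorizes over the paths.

A path contributes $\mathbf 1^\top[f_1]M_1[f_2]\cdots[f_p]\mathbf 1$, where $M_l$ is an entrywise power of $A$. This is at most $n\prod_l\|f_l\|_\infty\prod_l\|M_l\|$. Put $\epsilon=Ln^{-1/2}$. An edge of multiplicity $m$ has $\|M_l\|\le n\epsilon^m$. A simple edge has the better bound $\|A\|\le n\epsilon\cdot Kn^{-1/2}$. Hence the sum over $\iota|_U$ is at most
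$$|U|^{|U|}\,(Kn^{-1/2})^r\,n^{|U|}\,\epsilon^{\#\{\text{edges meeting }U\}} .$$

Now take absolute values in the remaining sum and drop injectivity. Each ring contributes at most the stated trace. Bound every edge not inside $V_0$ by $\epsilon$; there are at most $\Delta$ such edges. The set $V_0$ induces at most $\Delta$ paths of double edges, and a path with $k$ vertices contributes at most
$$\langle\omega,(S[\omega])^{k-1}\mathbf 1\rangle\le nL^2\bar\rho^k .$$
Such a path has $k$ vertices and $2(k-1)$ edges, so it accounts for exactly $1$ in $e(H)$. Collecting powers of $n$ proves the bound. Taking $U=\emptyset$ gives the last claim. ∎

**Lemma A.2.** *Suppose all degrees in $H$ are even and at most three vertices are marked. Suppose every unmarked vertex has degree at least $4$ and every ring contains a marked vertex. Then the vertices that are marked or not regular have total degree at most $C_0(\xi+r+1)$.*

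*Proof.* Vertices of degree other than $4$ have total degree at most $6\xi+6$, so they have at most $6\xi+6$ neighbors. At most six vertices lie in rings of length two. Every other non-regular vertex has degree $4$ and a simple edge to another vertex of degree $4$.

If there are $k$ vertices of this last kind, there are at least $k/2$ such edges. Each of these edges meets, or is joined by an edge to, at most $24$ of the others. A greedy choice gives an induced matching of size at least $k/50$, so $k\le50r$. ∎

We also use two classical results.

**The Kibble–Slepian formula** [Kib45, Sle72]. Let $\mathrm{He}_\gamma$ be the monic Hermite polynomials. For a set $V$ of at most $L$ indices, the density of $(g_i)_{i\in V}$ relative to independent standard Gaussians is
$$\sum_\Gamma\frac{A^\Gamma}{\Gamma!}\prod_{i\in V}\mathrm{He}_{\gamma_i}(g_i). \tag{A.1}$$
Here $\Gamma$ ranges over loopless multigraphs on $V$, with degrees $\gamma_i$, and $A^\Gamma=\prod_{i<j}A_{ij}^{\Gamma_{ij}}$, $\Gamma!=\prod_{i<j}\Gamma_{ij}!$. The multinomial theorem gives
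$$\prod_i\sqrt{\gamma_i!}\le|V|^{|\Gamma|}\,\Gamma!, \tag{A.2}$$
where $|\Gamma|$ is the number of edges. So by (A3) the series converges absolutely in $L^2$.

**The Mingo–Speicher bound** [MS12]. Consider a connected multigraph with no cut edge, loops allowed, whose edges carry $n\times n$ matrices $M_e$. The sum over all maps $\iota$ of the product of the corresponding entries is at most $n\prod_e\|M_e\|$ in absolute value.

### A.2 Proof of Proposition 5.1

The mean for $j=j'=0$ is immediate. In Steps 1–5, assume $m=j+j'\ge1$.

**Step 1: expansion.** We have
$$Z=\sum_{i_0,\dots,i_m}\ \prod_{k=1}^mW_{i_{k-1}i_k}\prod_{k=0}^mF_k(i_k).$$
Here $F_0=hg\tau$. If $j'\ge1$, then $F_j=\Lambda$ and $F_m=h'g\tau$. If $j'=0$, then $F_m=h'g\Lambda$. All other positions are called *ordinary* and have $F_k=\tau$.

We make three expansions: group the terms according to which indices coincide, write $W_{ii'}=A_{ii'}-A_{ii'}^2g_ig_{i'}$, and apply (A.1). This expresses $\mathbb EZ$ as a sum over *configurations* $(\pi,\mathcal C,\Gamma)$, where:

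- $\pi$ is a partition of $\{0,\dots,m\}$ that separates consecutive positions. Its blocks are the vertices, and $u_k$ denotes the block containing $k$.
- $\mathcal C\subset\{1,\dots,m\}$ is the set of steps at which the second term of $W$ is chosen.
- $\Gamma$ is a loopless multigraph on the vertices.

The associated diagram $H$ has a *walk edge* $u_{k-1}u_k$ for every step $k$, a parallel *correction edge* for every step in $\mathcal C$, and the *Gaussian edges* of $\Gamma$. Let $c_u$ and $\gamma_u$ be the correction and Gaussian degrees of $u$, and let $\Phi_u=\prod_{k\in u}F_k$. The configuration contributes $(-1)^{|\mathcal C|}\operatorname{val}(H)/\Gamma!$, with weights
$$f_u(i)=\mathbb E\big[\Phi_u(i)\,g_i^{c_u}\,\mathrm{He}_{\gamma_u}(g_i)\big].$$

Mark the vertices $u_0,u_j,u_m$. By (A4), $f_u=0$ unless $\deg u$ is even. An unmarked vertex of degree $2$ has weight $\mathbb E\tau_i=0$. So we may assume that the connected diagram $H$ satisfies the hypotheses of Lemma A.2. Let $\ell\le3$ be its number of vertices of degree $2$. Then $e(H)=(\ell-\xi)/2$.

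**Step 2: cancellation.** Call a vertex $u$ *transparent* in either of two cases:

- $c_u+\gamma_u=1$;
- $c_u+\gamma_u=2$ and $u$ consists of one ordinary position.

For a transparent vertex, $f_u$ depends on $(c_u,\gamma_u)$ only through their sum. This is because $\mathrm{He}_1(g)=g$ and $\mathbb E[\tau g^2]=\mathbb E[\tau\,\mathrm{He}_2(g)]$.

Call a step *removable* if its two endpoints are transparent and are joined by exactly one walk edge and one other edge. At the first removable step, switch that other edge between correction and Gaussian. This preserves $H$, the weights, $\Gamma!$ and the set of removable steps, and it reverses the sign. Hence we may discard all configurations that have a removable step.

**Step 3: most vertices are good.** Call a vertex *good* if it is unmarked and regular, and the walk passes through it twice, each time from one neighbor to the other. A good vertex has weight $v$. Let $V_0$ be the set of good vertices and $\Delta$ the total degree of the others. We claim that
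$$\Delta\le C_0(\xi+r+1). \tag{A.3}$$

The unmarked regular vertices form paths of double edges, which we call chains. By Lemma A.2 there are at most $C_0(\xi+r+1)$ chains. So it suffices to show that each chain has at most two vertices that are not good.

Every vertex in a chain has even walk degree. Hence the number of walk edges in a double edge has constant parity along the chain.

- If this parity is odd, every vertex of the chain is transparent. As no step is removable, the chain has only one vertex.
- If it is even, a vertex of the chain is good unless the walk turns back there. The walk makes at most two excursions into the chain, since only four edges leave it. Each excursion turns back at most once, since a second turn would traverse a double edge three times.

This proves (A.3).

**Step 4: summing the negligible configurations.** There are at most $L^{C_0\Delta}$ configurations with a given $\Delta$. Indeed, at most $\Delta$ positions lie in vertices that are not good, and all non-walk edges join such vertices. These data can be specified in $L^{C_0\Delta}$ ways. The remaining positions form at most $\Delta$ intervals. Each maximal path of good vertices is traversed from end to end by exactly two of these intervals. So $\pi$ is determined by a pairing of the intervals and a relative orientation for each pair.

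By Hölder's inequality, $|f_u|\le L^{C_0\deg u}\sqrt{\gamma_u!}$, and (A.2) absorbs the factorials. Also $\big|2|V_0|-m\big|\le\Delta$. By Lemma A.1 and (A.3), the configurations with given $(\ell,\xi,r)$ contribute at most
$$\bar\rho^{m/2}\,L^{C_0(\xi+r+1)}\,n^{(\ell-\xi-r)/2}.$$
For small $c_0$, those with $\xi+r\ge\ell-1$ sum to $O(n^{3/4}\bar\rho^{m/2})$.

**Step 5: the leading configurations.** It remains to treat $\xi+r\le\ell-2$. Then $\xi\le1$, so at most one vertex has degree above $4$.

If $r=0$, there is no simple edge. There is then no triple edge either, because a triple edge at a vertex of degree $4$ forces a simple edge. So all multiplicities are even. Halving them gives a connected graph with $\ell$ leaves, $\xi$ vertices of degree $3$, and all other degrees equal to $2$. In particular $\ell+\xi$ is even. Three cases remain.

*Case 1: $\ell=2$ and $\xi=r=0$.* Here $H$ is a path of double edges, and its leaves are marked.

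If $u_0=u_m$, the leaves are $\{0,m\}$ and $\{j\}$. The walk goes from one leaf to the other and back, so $j=j'$. We call this configuration the *mirror*.

If $u_0\ne u_m$, each double edge between them contains exactly one walk edge, and all other double edges contain two. So $u_0$, $u_m$ and the vertices between them are transparent, except possibly $u_j$ when it lies strictly between. As no step is removable, the stretch from $u_0$ to $u_m$ must be $u_0,u_j,u_m$. The leaves are then $u_0$ and $u_m$, so $j=j'=1$. We call this the *fork* of length one.

*Case 2: $\ell=3$, $\xi=1$ and $r=0$.* The vertices of degree $2$ are $u_0=\{0\}$, $u_j=\{j\}$ and $u_m=\{m\}$. The diagram is a tree of double edges with these three leaves and one branch vertex. The branches to $u_0$ and $u_m$ have length one, since otherwise the first or last step is removable. So $u_1=u_{m-1}$ is the branch vertex, from which the walk goes to $u_j$ and back, and $j=j'\ge2$. This is the *fork* of length $j$.

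*Case 3: $\ell=3$, $\xi=0$ and $r=1$.* The vertices of degree $2$ are as in Case 2. If $u_0u_1$ were a double edge, then $u_1$ would be an unmarked vertex of degree $4$ visited once, and the first step would be removable. So $u_0$ has two simple edges, and likewise $u_m$. We now exclude every structure that would give $r\ge2$.

- Suppose $u_0$ and $u_m$ are not adjacent. If they have a common neighbor, these three vertices induce a path with two simple edges. If not, $\{u_0,u_1,u_{m-1},u_m\}$ induces a union of paths with at least two simple edges. Hence $u_0$ and $u_m$ are joined by a Gaussian edge.
- If $u_1\ne u_{m-1}$, then $\{u_1,u_0,u_m\}$ induces a path with two simple edges. Hence $u_0,u_1,u_m$ form a triangle.
- Suppose there is another simple edge. If it meets $u_1$, it forms an induced path with $u_0u_1$. If not, it forms an induced matching with $u_0u_m$. Hence there is no other simple edge.

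The rest of $H$ is therefore a path of double edges from $u_1$ to $u_j$, possibly of length zero. The walk traverses it out and back, so $j=j'$. This is the *triangle*.

We conclude that there is no leading configuration when $j\ne j'$. Now let $j=j'\ge1$.

In the three families we may drop the injectivity constraint. Indeed, $e(H)\le3/2$ in each, and identifying two vertices lowers $e(H)$ by one. Remove the identified vertices and their neighbors from $V_0$, and apply the last claim of Lemma A.1. The resulting error is $O(L^{C_0}n^{1/2}\bar\rho^{m/2})$.

In each family, the path from $u_j$ to $u_1$ gives the linear functional $\langle\lambda,(S[v])^{j-1}\,\cdot\,\rangle$, applied to the following vector.

- For the mirror, the vertex $\{0,m\}$ has weight $bh^2$, and the vector is $S(bh^2)$.
- For the triangle, $u_0$ and $u_m$ have weight $ah$, and the vector is $\mathrm{diag}(A[ah]A[ah]A)$.
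- For the fork, $u_0$ and $u_m$ again have weight $ah$. Each of the two non-walk edges can be a correction edge or a Gaussian edge. The four signed weights at $u_1$ sum to $\mathbb E[\Phi_{u_1}(g^2-2g^2+\mathrm{He}_2(g))]=-\mathbb E\Phi_{u_1}$. So the vector is $-(S(ah))^2$.

These three vectors sum to $\sigma(h)$, which proves the formula for the mean.

**Step 6: the variance.** Fix $j$, and expand $\mathbb EZ^2$ as in Step 1, now with two walks. The number of vertices is bounded and all degrees are even.

Terms with $k$ Gaussian edges sum to at most $n^{O(1)}(CLn^{-1/2})^k$. So those with $k$ above a large constant contribute $O(1)$, both in $\mathbb EZ^2$ and in $(\mathbb EZ)^2$. Finitely many configurations remain.

A connected graph with even degrees has no cut edge, and the same holds for its quotients. Treat vertex weights as loops carrying diagonal matrices. Möbius inversion and the Mingo–Speicher bound then show that each remaining connected diagram has value $O(n)$.

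The disconnected configurations are disjoint unions $H_1\sqcup H_2$, with one component for each walk, and they match the terms of $(\mathbb EZ)^2$. The difference $\operatorname{val}(H_1)\operatorname{val}(H_2)-\operatorname{val}(H_1\sqcup H_2)$ is a finite sum of values of connected diagrams with even degrees, obtained by gluing $H_1$ to $H_2$. It is therefore $O(n)$. Hence $\operatorname{Var}Z=O(n)$. ∎

## Appendix B. Proof of Theorem 3.3

**Scalar functions.** Let $f=\sum_{|V|\le L}f_V$ be the Hoeffding decomposition under $\mathbb Q$. Thus $f_V$ depends only on $(y_i)_{i\in V}$ and is centered in each of these variables. Put $\psi_{\gamma,i}=\mathbb E[\mathrm{He}_\gamma(g_i)\mid y_i]$. This vanishes for odd $\gamma$, equals $t_i$ for $\gamma=2$, and has $L^2$ norm at most $\sqrt{\gamma!}$. By (A.1),
$$\mathbb E_{\mathbb P}f=\mathbb E_{\mathbb Q}[f\mathcal L],\qquad \mathcal L=\sum_{|V|\le L}\ \sum_\Gamma\frac{A^\Gamma}{\Gamma!}\prod_{i\in V}\psi_{\gamma_i,i},$$
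where $\Gamma$ ranges over multigraphs on $V$ whose degrees are all even and positive. Terms with different $V$ are orthogonal, so
$$\mathbb E_{\mathbb Q}\mathcal L^2=\sum_{k\le L}\frac1{k!}\sum_{\Gamma,\Gamma'\text{ on }\{1,\dots,k\}}\frac{\operatorname{val}(\Gamma+\Gamma')}{\Gamma!\,\Gamma'!},\qquad f_u(i)=\mathbb E[\psi_{\gamma_u,i}\psi_{\gamma'_u,i}]. \tag{B.1}$$
All degrees of $\Gamma+\Gamma'$ are even and at least $4$. A vertex of degree $4$ has $\gamma_u=\gamma_u'=2$ and weight $J$. Consequently, the split into $\Gamma$ and $\Gamma'$ along a ring or a chain of regular vertices is determined by one double edge, and there are at most three choices.

Rewrite (B.1) as a sum over isomorphism classes of pairs $(\Gamma,\Gamma')$, each divided by its number of automorphisms. Split each class into its rings and the remaining *core*. We apply Lemma A.1 with $\omega=J$, $\bar\rho=1$, and $V_0$ the set of regular vertices of the core.

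A ring of length $k$ contributes a factor at most $\operatorname{tr}([J]S)^k\le4K\theta^{k-2}$. If a ring type occurs $p$ times, it supplies at least $p!$ automorphisms. So the sum over all collections of rings gives a factor at most
$$\exp\Big(3\sum_{k\ge2}4K\theta^{k-2}\Big)\le e^{12K/\kappa}.$$

A core with parameter $\Delta$ is specified by at most $\Delta$ edges or chains between non-regular vertices. Each of these is described by its endpoints, its length and its split. So there are at most $L^{C_0\Delta}$ such cores.

A nonempty core has $\xi+r\ge1$, since otherwise all its components are rings. It also has $e(H)=-\xi/2$. By Lemmas A.1 and A.2 and (A.2), the nonempty cores contribute at most
$$\sum_{\xi+r\ge1}L^{C_0(\xi+r+1)}\,n^{-(\xi+r)/2}=o(1).$$
Thus $\mathbb E_{\mathbb Q}\mathcal L^2\le C$, and Cauchy–Schwarz proves the first inequality.

**Matrix-valued functions.** For a polynomial $\varphi$ in $(g_i)_{i\in V}$, Gaussian integration by parts gives
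$$\mathbb E_{\mathbb P}\big[\varphi\,(\beta^*\beta^{*\top}-I)\big]=\sum_{i,j\in V}x_ix_j^\top\,\mathbb E_{\mathbb P}[\partial_i\partial_j\varphi].$$
Insert (A.1) and integrate by parts under $\mathbb Q$. This raises the Hermite degrees at $i$ and at $j$ by one each. Both sides of the resulting identity are continuous in $\varphi\in L^2(\mathbb Q)$, so it applies to $\varphi=\mathbb E[f_V\mid g]$. We obtain
$$\mathbb E_{\mathbb P}\langle F,\beta^*\beta^{*\top}-I\rangle=\sum_{i,j}\mathbb E_{\mathbb Q}\big[(XFX^\top)_{ij}\,\mathcal L_{ij}\big].$$
Here $\mathcal L_{ij}$ is defined like $\mathcal L$, with $V\ni i,j$ and with $\gamma_u$ replaced by $\gamma_u+\mathbb 1_{u=i}+\mathbb 1_{u=j}$. These shifted degrees must be even and positive.

The sum $\sum_{i,j}\mathbb E_{\mathbb Q}\mathcal L_{ij}^2$ has the form (B.1) with an ordered pair of roots, possibly equal. Mark the roots, exclude them from $V_0$, and include their components in the core. All degrees of $\Gamma+\Gamma'$ are still even, and distinct roots each have degree at least $2$.

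Hence $e(H)=e_0-\xi/2$, where $e_0\in\{0,\frac12,1\}$ is the contribution of roots of degree below $4$. The shifts and the choice of roots cost a factor $L^{C_0(\Delta+1)}$. As before, the cores with $e_0\le\frac12$ or $\xi+r\ge1$ contribute $O(n^{3/4})$.

The remaining cores have $e_0=1$ and $\xi=r=0$. Such a core is either one isolated root, or a path of double edges joining two distinct roots. In the second case $\Gamma=\Gamma'$ along the path. All weights equal $J$, so these cores contribute at most
$$\sum_{k\ge0}\langle J,(S[J])^k\mathbf 1\rangle\le\frac{2n}{1-\theta}.$$
Including the rings, $\sum_{i,j}\mathbb E_{\mathbb Q}\mathcal L_{ij}^2\le Cn\le CKd$.

Since $\|XFX^\top\|_F\le K\|F\|_F$, Cauchy–Schwarz bounds $\mathbb E_{\mathbb P}\langle F,\beta^*\beta^{*\top}-I\rangle$ as required. Finally, apply the first inequality to $\operatorname{tr}F$ and use $|\operatorname{tr}F|\le\sqrt d\,\|F\|_F$. This bounds $\mathbb E_{\mathbb P}\langle F,I\rangle$ and completes the proof. ∎

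## Appendix C. Proof of Theorem 3.2

*Item 1.* For $\tau=t$ we have $a=v=J$. So $\mu=\rho=\theta$ and $\mu-\sqrt\rho\ge c$, and Theorem 3.1 applies.

Under the gap condition, w.h.p. $\hat\mu>1$. Since $t_i\ge-1$, the matrix $D_z=X^\top T(z+T)^{-1}X$ is defined for real $z\ge\hat\mu$, and
$$\det(I-D_z)=\det(z-B)/\det(z+T).$$
Thus $1$ is not an eigenvalue of $D_z$ for $z>\hat\mu$. Since $D_z\to0$ as $z\to\infty$, continuity gives $\lambda_1(D_{\hat\mu})=1$.

If $D_{\hat\mu}\beta=\beta$, then $u=(\hat\mu+T)^{-1}X\beta$ satisfies $\beta=X^\top Tu$ and $Bu=\hat\mu u$. So the principal eigenvector of $D_{\hat\mu}$ is unique up to scale and is given by (2.2).

*Item 2.* The norm of $D$ is bounded deterministically. For a fixed polynomial $\varphi$, the matrix $\varphi(D)$ has bounded degree. Theorem 3.3 gives
$$\tfrac1d\,\mathbb E_{\mathbb P}\langle\beta^*,\varphi(D)\beta^*\rangle\le C\,(\mathbb E_{\mathbb Q}\zeta)^{1/2},\qquad \zeta=\tfrac1d\operatorname{tr}\varphi(D)^2,$$
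where $C$ does not depend on $\varphi$.

Changing one label changes $D$ by a bounded rank-one matrix, and so changes $\zeta$ by $O(1/d)$. The Efron–Stein inequality gives $\operatorname{Var}_{\mathbb Q}\zeta=O(1/n)$. Applying Theorem 3.3 to $\zeta-\mathbb E_{\mathbb Q}\zeta$ shows that $\mathbb E_{\mathbb P}\zeta-\mathbb E_{\mathbb Q}\zeta\to0$. Hence
$$\limsup_{n\to\infty}\tfrac1d\,\mathbb E_{\mathbb P}\langle\beta^*,\varphi(D)\beta^*\rangle\le C\Big(\int\varphi^2\,d\nu\Big)^{1/2}. \tag{C.1}$$
By uniform approximation, (C.1) extends to all continuous $\varphi$. It is also unchanged by $o_{\mathbb P}(1)$ perturbations of $D$ in operator norm when $\varphi$ is bounded.

For the first claim, take a continuous $0\le\varphi\le1$ that vanishes up to $\lambda_+$ and equals $1$ beyond $\lambda_++\epsilon$. The right-hand side of (C.1) is then zero.

For the second claim, take a continuous $0\le\varphi\le1$ that vanishes up to $\lambda_+-2\epsilon$ and equals $1$ beyond $\lambda_+-\epsilon$. W.h.p. $\lambda_1(D)\ge\lambda_+-\epsilon$. So the squared overlap of a principal eigenvector is at most $\langle\beta^*,\varphi(D)\beta^*\rangle/\|\beta^*\|^2$. As $\epsilon\to0$, the right-hand side of (C.1) tends to $C\,\nu(\{\lambda_+\})^{1/2}=0$. ∎
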